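\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\restriction}{\mathbin\upharpoonright}
\newcommand{\s}{\subseteq}
\newcommand{\LP}{L(\mathcal P(\kappa))}
\newcommand{\R}{\mathcal R}
\newcommand{\zf}{\textsf{\textup{ZF}}}
\newcommand{\zfc}{\textsf{\textup{ZFC}}}
\newcommand{\ad}{\textsf{\textup{AD}}}
\newcommand{\dc}{\textsf{\textup{DC}}}
\newcommand{\gch}{\textsf{\textup{GCH}}}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\dom}{dom}
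\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\code}{code}

\title[Infinite exponent partition relations in $L(\mathcal P(\kappa))$]{Infinite exponent partition relations at successors of singular cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\kappa$ be a strong limit cardinal of countable cofinality above a supercompact cardinal. We prove that $L(\mathcal P(\kappa))$ satisfies $\kappa^+\to(\kappa^+)^\alpha_\kappa$ for every countable $\alpha$, which is the largest possible range of exponents. We also prove that every subset of $\kappa^+$ in $L(\mathcal P(\kappa))$ is $\Delta_1$-definable over $H_{\kappa^+}$. No forcing is involved. The same conclusions follow from $I_0(\kappa)$, and this settles Woodin's problem on the partition property of $\kappa^+$ in $L(V_{\kappa+1})$. Relative to one supercompact cardinal they are consistent at $\kappa=\aleph_\omega$.
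\end{abstract}

\maketitle

\section{Introduction}

Three classical theorems describe $\omega_1$ under the Axiom of Determinacy. Solovay proved that the club filter on $\omega_1$ is an ultrafilter, and that each subset of $\omega_1$ is constructible from a real. Martin proved the partition relation $\omega_1\to(\omega_1)^{\omega_1}_2$; see \cite[\S28]{Kan} for all three. Partition relations with infinite exponent contradict the Axiom of Choice, and much of the structure theory of $L(\mathbb R)$ under $\ad$ rests on them.

\smallskip

If $\kappa$ is a strong limit cardinal of countable cofinality, then $\LP$ is a candidate for a higher $L(\mathbb R)$, with $\kappa^+$ in the place of $\omega_1$. (At singular strong limits of uncountable cofinality this model satisfies choice \cite{She97}.) The comparison originates in Woodin's work on the axiom $I_0(\kappa)$, which postulates an elementary embedding of $L(V_{\kappa+1})$ into itself with critical point below $\kappa$. Under this axiom $\kappa^+$ is measurable in $L(V_{\kappa+1})=\LP$ \cite{Woo11}, the perfect set theorem holds there \cite{Cra15}, and squares and scales fail there \cite{ST17}. Dimonte, Poveda and Thei \cite{DPT} obtained the perfect set theorem in a Prikry-type extension from a much weaker hypothesis. Poveda and Thei \cite{PT} then recovered many of the combinatorial consequences of $I_0$ in the same extension. They also proved a Ramsey theorem for ordinal definable colorings of $[\kappa]^\omega$, with countable homogeneous sets.

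\smallskip

Martin's theorem has had no counterpart in either setting. Assuming $I_0(\kappa)$, Woodin considered colorings of $[\kappa^+]^\alpha$, for countable $\alpha$, that lie in an initial segment of $L(V_{\kappa+1})$. He obtained homogeneous sets of any countable order type. The following problem remained; see the surveys \cite{Cra17} and \cite[\S9]{Dim18}.

\begin{quote}
Does $I_0(\kappa)$ imply that $L(V_{\kappa+1})$ satisfies $\kappa^+\to(\kappa^+)^\alpha_\kappa$ for all $\alpha<\omega_1$?
\end{quote}

We show that it does, and that the reason has little to do with rank-into-rank embeddings. We identify $[A]^\alpha$ with the set of increasing functions from $\alpha$ to $A$. Let $[A]^\alpha_*$ consist of those $s\in[A]^\alpha$ such that, for all $i<\alpha$,
$$\cf(s(i))=\omega\quad\text{and}\quad \sup\nolimits_{i'<i}s(i')<s(i).$$

\begin{theorem}[Main theorem]\label{thm: main}
Let $\kappa$ be a strong limit cardinal of cofinality $\omega$, and suppose that there is a supercompact cardinal below $\kappa$. Then the following hold in $\LP$:
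\begin{enumerate}
\item $\kappa^+\to(\kappa^+)^\alpha_\kappa$ for every $\alpha<\omega_1$. In fact, every $c\colon[\kappa^+]^\alpha\to\kappa$ is constant on $[C]^\alpha_*$ for some club $C\s\kappa^+$;
\item the club filter restricted to $E^{\kappa^+}_\omega$ is a normal ultrafilter;
\item every subset of $\kappa^+$ is $\Delta_1$-definable over $(H_{\kappa^+},\in)$ with parameters.
\end{enumerate}
\end{theorem}

The homogeneous sets and the clubs belong to $\LP$. Clause (1) is optimal in two ways: in $\LP$ the relation fails for the exponent $\omega_1$, and no cardinal below $\kappa^+$ satisfies a relation with infinite exponent (Proposition~\ref{prop: limits}). Clause (3) corresponds to Solovay's theorem that under $\ad$ each subset of $\omega_1$ is $\boldsymbol\Pi^1_1$ in the codes.

Combining Theorem~\ref{thm: main} with Cramer's inverse limit reflection \cite{Cra15} solves the problem above.

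\begin{theorem}\label{thm: I0}
If $I_0(\kappa)$ holds, then clauses \textup{(1)--(3)} of Theorem~\ref{thm: main} hold in $L(V_{\kappa+1})$.
\end{theorem}

The new content of Theorem~\ref{thm: I0} lies in clauses (1) and (3). Clause (2) is the subject of \cite[Question~9.3]{Dim18}, and the closest earlier result is due to Cramer \cite{Cra15}. From a hypothesis slightly beyond $I_0$ he proved that $L(V_{\kappa+1})$ contains no two disjoint subsets of $E^{\kappa^+}_\omega$ that are stationary in $V$. Another route to clause (2) under $I_0$, through $\mathbb U(j)$-representability, is discussed in \cite[\S9]{Dim18}.

Since $\kappa$ need not be a limit of large cardinals, a small collapse moves the result to the first singular cardinal.

\begin{theorem}\label{thm: aleph omega}
If a supercompact cardinal is consistent, then so is $\zfc+\gch$ together with clauses \textup{(1)--(3)} for $\kappa=\aleph_\omega$. In particular, so is the theory
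$$\zf+\dc_{\aleph_\omega}+\forall\alpha<\omega_1\ \ \aleph_{\omega+1}\to(\aleph_{\omega+1})^\alpha_{\aleph_\omega}.$$
\end{theorem}

The games of Solovay and Martin are not available here, because the reals are well-orderable in $\LP$. Our proof has two parts. First we reflect $\kappa$ below the supercompact cardinal, and show that at the reflected cardinal all sets in $\LP$ are weakly homogeneous by means of only $\kappa$ many measures. It follows that the color of a sequence $\langle\otp(N\cap W_i)\mid i<\alpha\rangle$ does not depend on the choice of a suitable elementary submodel $N$. Then we stretch $N$ so that this sequence becomes any prescribed member of $[C]^\alpha_*$. To keep $C$ inside $\LP$ we use only towers of measures whose countable completeness is certified by a well-ordering of size at most $\kappa$. These obey a boundedness lemma.

Several ingredients are borrowed. The use of images of measures under an elementary embedding comes from Woodin's theorems on weakly homogeneous trees, and the end-extension of submodels by measures is standard; see \cite{MW08,Lar04}. Claim~\ref{claim: projection} is an alternating chain argument of the kind familiar from model theory and from the generic absoluteness of $\mathbb R^\#$. The passage from boundedness to a homogeneous club follows Solovay and Martin.

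\smallskip

Section~\ref{sec: prelim} contains the preliminaries and the limitations on Theorem~\ref{thm: main}. In Section~\ref{sec: wh} we prove the weak homogeneity theorem, and in Section~\ref{sec: partition} we prove Theorem~\ref{thm: main}. Theorems~\ref{thm: I0} and~\ref{thm: aleph omega} are derived in Section~\ref{sec: applications}. Section~\ref{sec: questions} lists some open questions.

\section{Preliminaries}\label{sec: prelim}

We work in $\zfc$. In this section $\kappa$ is a strong limit cardinal of cofinality $\omega$ with $\kappa>\omega$, and $\langle\kappa_n\mid n<\omega\rangle$ is an increasing sequence of regular cardinals cofinal in $\kappa$. For an ultrafilter $U$ we read $\forall^Uv$ as ``for $U$-almost all $v$''. If $X$ is an extensional set, $\pi_X$ denotes its transitive collapse map.

\subsection{Review of $\kappa$-reals and sharps}
Note that $|H_\kappa|=\kappa$. The members of $\R_\kappa:={}^\omega H_\kappa$ are called \emph{$\kappa$-reals}. A set $A\s\kappa$ is coded by the $\kappa$-real $\langle A\cap\kappa_n\mid n<\omega\rangle$, so each element of $H_{\kappa^+}$ is definable over $H_{\kappa^+}$ from a $\kappa$-real. The model $\LP=L(H_{\kappa^+})$ satisfies $\dc_\kappa$ \cite[\S2.1]{PT}. It contains all sequences of length at most $\kappa$ from $\kappa^+$.

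For a transitive set $H$, the sharp $H^\#$ is the theory of $L(H)$ with constants for $H$, for its elements, and for an increasing $\omega$-sequence of Silver indiscernibles. We suppress the constants for $H$ and the indiscernibles. The following is standard; the treatment of $\mathbb R^\#$ in \cite{Sol78} applies to any $H$.

\begin{fact}\label{fact: sharps}
Let $H=H_{\kappa^+}$ and let $\theta>\kappa^+$ be a limit ordinal.
\begin{enumerate}
\item If there is a measurable cardinal above $\kappa$, then $H^\#$ exists.
\item If $H^\#$ exists, then each $B\s\R_\kappa$ in $L(H)$ equals $\{x\mid\varphi(x,z)\in H^\#\}$ for some formula $\varphi$ and some $z\in\R_\kappa$.
\item The statement ``$S=H^\#$'' is absolute between $V_\theta$ and $V$.
\item If $P$ is transitive, $k\colon P\to V_\theta$ is elementary, $k(H')=H$ and $k(S')=H^\#$, then $S'=(H')^\#$.
\end{enumerate}
\end{fact}

For (3) and (4), recall that the sharp is the unique theory that satisfies certain first-order conditions and whose term models over countable ordinals are well-founded. In (4), the map $k$ embeds each term model of $S'$ into one of $H^\#$.

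\subsection{Review of weakly homogeneous trees}
If $T$ is a tree on $H_\kappa\times Z$ and $u\in{}^nH_\kappa$, then $T_u:=\{f\in{}^nZ\mid(u,f)\in T\}$. As usual, $p[T]\s\R_\kappa$ is the projection of the set of branches of $T$. A sequence $\langle\nu_n\mid n<\omega\rangle$ of ultrafilters on the sets ${}^nZ$ is \emph{countably complete} if, whenever $A_n\in\nu_n$ for all $n$, there is $f\in{}^\omega Z$ with $f\restriction n\in A_n$ for all $n$.

\begin{definition}
A set $B\s\R_\kappa$ is \emph{$(\kappa,\sigma)$-weakly homogeneous} if there are a tree $T$ on some $H_\kappa\times Z$ and a set $\mathcal M$ of $\sigma$-complete ultrafilters such that:
\begin{enumerate}
\item $p[T]\s B$;
\item for each $x\in B$ there is a countably complete sequence $\langle\nu_n\mid n<\omega\rangle$ of members of $\mathcal M$ with $T_{x\restriction n}\in\nu_n$ for all $n$;
\item $|\mathcal M|\leq\kappa$.
\end{enumerate}
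\end{definition}

The last clause carries all the strength. Without it, principal ultrafilters would do for every $B$.

\subsection{Consequences and limits of the partition property}

\begin{lemma}\label{lemma: club form}
Suppose that in $\LP$, for each $\alpha<\omega_1$, every $c\colon[\kappa^+]^\alpha\to\kappa$ is constant on $[C]^\alpha_*$ for some club $C$. Then clauses \textup{(1)} and \textup{(2)} of Theorem~\ref{thm: main} hold in $\LP$.
\end{lemma}
\begin{proof}
Work in $\LP$. Let $\langle\gamma_\xi\mid\xi<\kappa^+\rangle$ enumerate a club $C$. Then $A=\{\gamma_{\omega\cdot(\xi+1)}\mid\xi<\kappa^+\}$ satisfies $[A]^\alpha\s[C]^\alpha_*$, which gives (1).

The case $\alpha=1$ says that the club filter on $E:=E^{\kappa^+}_\omega$ is a $\kappa^+$-complete ultrafilter. Let $f$ be regressive on $E$. Color a pair $\beta<\gamma$ from $E$ according to whether $f(\gamma)<\beta$, and let $C$ be a club as in the hypothesis. Some $\gamma\in C\cap E$ is a limit point of $C\cap E$, so $f(\gamma)<\beta$ holds for some pair from $C\cap E$, and hence for all. Thus $f$ is bounded almost everywhere. By completeness it is constant almost everywhere.
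\end{proof}

The first clause of the next proposition shows that the Ramsey theorem of \cite{PT} does not extend to colorings with parameters, which was asked in \cite[\S4]{PT}. The second clause is known (see \cite{Cra17}), and we include a short proof.

\begin{prop}\label{prop: limits}
In $\LP$ we have $\kappa\nrightarrow(\omega)^\omega_2$ and $\kappa^+\nrightarrow(\kappa^+)^{\omega_1}_2$.
\end{prop}
\begin{proof}
By choice in $V$ there is $c_0\colon[\kappa]^\omega\to2$ with no infinite homogeneous set. Its restriction to the bounded sets belongs to $H_{\kappa^+}$. Give each bounded $s$ the color $c_0(s)$, and each unbounded $s$ the color $c_0(\{n\mid s\cap[\kappa_n,\kappa_{n+1})\neq\emptyset\})$. This coloring is in $\LP$ and has no infinite homogeneous set.

For $f\colon\omega_1\to\kappa^+$ and uncountable $A\s\omega_1$, let $\|f\|_A$ be the rank of $f$ under domination on a co-countable subset of $A$, as in \cite{GH75}. For countable $A$ put $\|f\|_A=\infty$. These ranks are computed correctly in $\LP$. The rank does not decrease when $A$ shrinks. An induction, gluing functions along disjoint sets, gives $\|f\|_{\bigcup_nB_n}=\min_n\|f\|_{B_n}$.

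Fix sets $A_n\s\omega_1$, $n<\omega$, that separate the points of $\omega_1$. For each $f$ there is a least $n=n(f)$ with $\|f\|_{A_n}=\|f\|_{\omega_1\setminus A_n}$. Indeed, otherwise let $B_n$ be whichever of $A_n$ and $\omega_1\setminus A_n$ gives the larger rank. Then $\|f\|_{\bigcup_nB_n}>\|f\|_{\omega_1}$, although $\bigcup_nB_n$ omits at most one point.

Color $s\in[\kappa^+]^{\omega_1}$ by $0$ if its even and odd subsequences have the same value of $n(\cdot)$, and by $1$ otherwise. Suppose that $h$ enumerates a homogeneous set of size $\kappa^+$, and put $f_\gamma(\xi)=h(\omega_1\cdot\xi+\gamma)$ for $\gamma,\xi<\omega_1$. Two of the values $n(f_\gamma)$ coincide, so the color is $0$. Let $n=n(f_0)=n(f_2)$, and let $f$ agree with $f_0$ on $A_n$ and with $f_1$ elsewhere. Then $n(f)=n(f_2)=n$. But
$$\|f\|_{A_n}=\|f_0\|_{A_n}=\|f_0\|_{\omega_1\setminus A_n}<\|f\|_{\omega_1\setminus A_n},$$
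which is a contradiction.
\end{proof}

\section{Weak homogeneity of the sets in $\LP$}\label{sec: wh}

In this section and the next, $\delta^*$ is supercompact and $\kappa^*>\delta^*$ is a strong limit cardinal of cofinality $\omega$. Our goal is Theorem~\ref{thm: main} for $\kappa^*$. The letters $\delta$ and $\kappa$ are reserved for reflections of these cardinals.

\subsection{Reflecting the singular cardinal}\label{subsec: reflection}
Fix an increasing sequence $\vec\kappa^*=\langle\kappa^*_n\mid n<\omega\rangle$ of regular cardinals above $\delta^*$, cofinal in $\kappa^*$. Put
$$H^*=H_{\kappa^*},\qquad H^*_n=H_{\kappa^*_n},\qquad\theta=(\kappa^*)^++\omega,\qquad\chi=\theta+\omega.$$
Let $\mathcal E$ be the set of all $Y\prec V_\theta$ such that $|Y|<\delta^*$, $\vec\kappa^*\in Y$ and ${}^\omega(Y\cap H^*)\s Y$. Each subset of $V_\theta$ of size less than $\delta^*$ is contained in a member of $\mathcal E$. So we may fix a $\delta^*$-complete ultrafilter $U$ on $\mathcal E$ that is \emph{fine}, meaning that $\forall^UY\,(a\in Y)$ for each $a\in V_\theta$.

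A \emph{Magidor model} is an $X\prec V_\chi$ of size less than $\delta^*$ such that $\delta^*,\vec\kappa^*,U\in X$, the set $\delta_X:=X\cap\delta^*$ is an ordinal, and the transitive collapse of $X$ is a rank $V_{\chi_X}$. Then $j_X:=\pi_X^{-1}\colon V_{\chi_X}\to V_\chi$ has critical point $\delta_X$ and sends it to $\delta^*$. By Magidor's argument \cite{Mag71} (see \cite[Theorem~22.10]{Kan}), each subset of $V_\chi$ of size less than $\delta^*$ is contained in a Magidor model.

Fix a Magidor model $X_0$, and write $j_0=j_{X_0}$ and $\chi_0=\chi_{X_0}$. Let $\delta$, $\kappa$ and $\kappa_n$ be the preimages of $\delta^*$, $\kappa^*$ and $\kappa_n^*$ under $j_0$. Thus $\delta<\kappa<\delta^*<\kappa^*$, and $\kappa$ is a strong limit cardinal of cofinality $\omega$.

\begin{lemma}\label{lemma: reflection}\hfill
\begin{enumerate}
\item There is a fine $\delta$-complete ultrafilter on $\mathcal P_\delta(\kappa)$.
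\item For unboundedly many $W<\delta^*$ there is an elementary $j\colon V_{\chi_0}\to V_{\chi'}$, for some $\chi'<\delta^*$, with $\crit(j)=\delta$ and $j(\delta)=W$.
\item $(\LP,\in,\kappa)$ and $(L(\mathcal P(\kappa^*)),\in,\kappa^*)$ satisfy the same sentences.
\end{enumerate}
\end{lemma}
\begin{proof}
Clause (1) holds by the elementarity of $j_0$. For (2), let $\gamma<\delta^*$ be given with $\gamma>\delta$, take a Magidor model $X\supseteq X_0\cup\{\gamma\}$, and put $j=j_X^{-1}\circ j_0$. For (3), the sharp of $H_{\kappa^+}$ exists because $\delta^*$ is measurable. By Fact~\ref{fact: sharps}(3), $j_0$ sends it to the sharp of $H_{(\kappa^*)^+}$.
\end{proof}

By clause (3), it suffices to prove the conclusions of Theorem~\ref{thm: main} for $\kappa$.

\subsection{The representation theorem}

\begin{theorem}\label{thm: wh}
Every $B\s\R_\kappa$ in $\LP$ is $(\kappa,\sigma)$-weakly homogeneous for all $\sigma<\delta^*$.
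\end{theorem}
\begin{proof}
For a fixed $z\in\R_\kappa$, weak homogeneity is preserved under preimages by the map $x\mapsto\langle(x(n),z(n))\mid n<\omega\rangle$. By Fact~\ref{fact: sharps}(2) we may therefore assume that $B=\{x\in\R_\kappa\mid\varphi(x)\in(H_{\kappa^+})^\#\}$. Put
$$B^*:=j_0(B)=\{x\in\R_{\kappa^*}\mid\varphi(x)\in(H_{(\kappa^*)^+})^\#\}.$$
The map $j_0$ identifies $H_\kappa$ with $X_0\cap H^*$. Since $j_0(x)=j_0\circ x$ for $x\in\R_\kappa$, it also identifies $\R_\kappa$ with ${}^\omega(X_0\cap H^*)\s X_0$, and $B$ with $B^*\cap X_0$. So it is enough to find a tree on $(X_0\cap H^*)\times H^*$, together with $\kappa$ many ultrafilters, that represents $B^*\cap X_0$.

Extend $X_0$ to a chain $X_0\s X_1\s\cdots$ of Magidor models. Writing $\delta_i=\delta_{X_i}$ and $j_i=j_{X_i}$, we arrange that $\sigma\leq\delta_1$ and $|X_i|<\delta_{i+1}$. For $i\geq1$ let
$$U_i:=\{A\s\mathcal E\mid j_i^{-1}[A]\in j_i^{-1}(U)\}.$$
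Because $X_i$ collapses to a rank, $U_i$ is a $\delta_i$-complete ultrafilter on $\mathcal E$. It concentrates on $\mathcal E\cap X_i$, and it agrees with $U$ on the sets that belong to $X_i$. For the same reason, $X_i$ contains all $\omega$-sequences from $X_i\cap H^*$, and
\begin{equation}\label{eq: trace}
\text{if $A\s K\in X_i$, then some $A'\s K$ in $X_i$ satisfies $A'\cap X_i=A\cap X_i$.}
\end{equation}

For $n\geq1$, call a tuple $(x,Y_1,\dots,Y_n,Z)\in\R_{\kappa^*}\times\mathcal E^{n+1}$ \emph{admissible} if
$$x\in B^*\cap X_0,\qquad X_{i-1}\cap V_\theta\s Y_i\in X_i\ \ (1\leq i\leq n),\qquad X_n\cap V_\theta\s Z.$$
In that case $|Y_i|<\delta_i$, so $Y_i\s X_i$, and therefore $x\in Y_1\prec\dots\prec Y_n\prec Z$. Define
$$d(x,Y_1,\dots,Y_n,Z):=\big\langle\pi_Z[Z],\ \pi_Z(\vec\kappa^*),\ \pi_Z(x),\ \langle\pi_Z[Y_i]\mid1\leq i\leq n\rangle,\ \pi_Z\restriction(Y_n\cap H^*_n)\big\rangle.$$
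We use this definition for all tuples with $x\in Z$ and $Y_1,\dots,Y_n\s Z$, admissible or not, and let $d$ be $\emptyset$ on the remaining tuples. The value lies in $H_n^*$. Put
$$F_n(x,Y_1,\dots,Y_n,Z):=\langle d(x,Y_1,\dots,Y_m,Z)\mid1\leq m\leq n\rangle\in{}^nH^*_n.$$
The definition of $F_n$ does not mention the models $X_i$, so $F_n\in X_0$.

Let $T$ consist of the empty node and all pairs $(x\restriction n,F_n(x,Y_1,\dots,Y_n,Z))$ that arise from admissible tuples. This is a tree.

\begin{claim}\label{claim: projection}
$p[T]\s B^*\cap X_0$.
\end{claim}
\begin{proof}[Proof of claim]
Let $(x,f)$ be a branch. Then $x\in{}^\omega(X_0\cap H^*)\s X_0$. For each $n\geq1$ choose an admissible tuple $(x^n,Y^n_1,\dots,Y^n_n,Z^n)$ that yields $(x\restriction n,f\restriction n)$, and write $\pi^n=\pi_{Z^n}$. The objects
$$M=\pi^n[Z^n],\qquad\langle\bar\kappa_m\mid m<\omega\rangle=\pi^n(\vec\kappa^*),\qquad\bar x=\pi^n(x^n),$$
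$$M_i=\pi^n[Y_i^n],\qquad q_i=\pi^n\restriction(Y^n_i\cap H_i^*)$$
are recorded in $f$, so they do not depend on $n\geq i$. We have $M_1\prec M_2\prec\dots\prec M$ and $q_1\s q_2\s\cdots$. Put $M_\omega=\bigcup_iM_i$, $X_\omega=\bigcup_iX_i\cap V_\theta$ and $q=\bigcup_iq_i$. Let $\bar H_n=(H_{\bar\kappa_n})^M$ and $\bar H=\bigcup_n\bar H_n$.

For $1\leq i\leq n$, the map $q_n$ carries $Y^n_i\cap H_n^*$ onto $M_i\cap\bar H_n$, and $Y_i^n$ lies between $X_{i-1}\cap V_\theta$ and $X_i$. Letting $n$ grow, we see that $q$ is an $\in$-isomorphism of $X_\omega\cap H^*$ onto $M_\omega\cap\bar H$, and that
\begin{equation}\label{eq: sandwich}
q[X_{i-1}\cap H^*]\ \s\ M_i\cap\bar H\ \s\ q[X_i\cap H^*]\qquad(i\geq1).
\end{equation}
Also $\bar x=q\circ x$. Indeed, if $n>k$ and $x(k)\in H^*_n$, then $\bar x(k)=\pi^n(x(k))=q_n(x(k))$.

An $\omega$-sequence from $X_\omega\cap H^*$ belongs to $X_\omega$ if and only if its range is contained in some $X_i$. By the closure requirement in the definition of $\mathcal E$, an $\omega$-sequence from $M_\omega\cap\bar H$ belongs to $M_\omega$ if and only if its range is contained in some $M_i$. So \eqref{eq: sandwich} gives
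\begin{equation}\label{eq: same reals}
u\in X_\omega\iff q\circ u\in M_\omega\qquad\text{for all }u\in{}^\omega(X_\omega\cap H^*).
\end{equation}

Let $P$ and $Q$ be the transitive collapses of $X_\omega$ and $M_\omega$. Both embed elementarily into $V_\theta$. On $X_\omega\cap H^*$ we have $\pi_{X_\omega}=\pi_{M_\omega}\circ q$. Hence $P$ and $Q$ have the same version $\kappa'$ of $\kappa^*$ and the same $H_{\kappa'}$, and $x$ and $\bar x$ collapse to the same sequence $x'$. By \eqref{eq: same reals} they have the same $\kappa'$-reals. So they have the same subsets of $\kappa'$, and the same version $H'$ of $H_{(\kappa^*)^+}$. By Fact~\ref{fact: sharps}(4), each of them computes the true sharp of $H'$.

Since $x^1\in B^*$, elementarity on the side of $Q$ gives $\varphi(x')\in(H')^\#$. Elementarity on the side of $P$ now gives $x\in B^*$.
\end{proof}

For $x\in B^*\cap X_0$ and $n\geq1$ define an ultrafilter $\nu^x_n$ on ${}^nH^*$ by
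$$A\in\nu_n^x\iff\forall^{U_1}Y_1\cdots\forall^{U_n}Y_n\,\forall^UZ\ \ F_n(x,Y_1,\dots,Y_n,Z)\in A,$$
and let $\nu^x_0$ be the principal ultrafilter on $\{\emptyset\}$. Each $\nu_n^x$ is $\delta_1$-complete, and so $\sigma$-complete.

\begin{claim}
$T_{x\restriction n}\in\nu_n^x$ for all $n$, and $\langle\nu_n^x\mid n<\omega\rangle$ is countably complete.
\end{claim}
\begin{proof}[Proof of claim]
For $a\in X_{i-1}\cap V_\theta$, the set $\{Y\mid a\in Y\}$ lies in $U\cap X_i\s U_i$. Since $|X_{i-1}|<\delta_i$, it follows that $U_i$-almost every $Y$ satisfies $X_{i-1}\cap V_\theta\s Y\in X_i$. Likewise $U$-almost every $Z$ includes $X_n\cap V_\theta$. So almost all tuples are admissible, and the first assertion follows.

Let $A_n\in\nu^x_n$ for all $n$. By the countable completeness of the $U_k$, choose $Y_1,Y_2,\dots$ in turn so that for all $n\geq k$
$$\forall^{U_{k+1}}Y'_{k+1}\cdots\forall^{U_n}Y'_n\,\forall^UZ\ \ F_n(x,Y_1,\dots,Y_k,Y'_{k+1},\dots,Y_n',Z)\in A_n.$$
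Then choose one $Z$ with $F_n(x,Y_1,\dots,Y_n,Z)\in A_n$ for all $n\geq1$. These values are the initial segments of a single $f\in{}^\omega H^*$.
\end{proof}

There may be $2^\kappa$ choices for $x$. The point of the construction is that there are far fewer ultrafilters.

\begin{claim}
For each $n\geq1$, the set $\{\nu_n^x\mid x\in B^*\cap X_0\}$ has size at most $\kappa$.
\end{claim}
\begin{proof}[Proof of claim]
Let $K_{n+1}={}^nH_n^*$, and for $k\leq n$ let $K_k$ be the set of all ultrafilters on $K_{k+1}$. As $\kappa^*$ is a strong limit, each $K_k$ is in $H^*$. Put $\tau_{n+1}=F_n$. By downward recursion on $k\leq n$ define $\tau_k\colon\R_{\kappa^*}\times\mathcal E^k\to K_k$ by
$$\tau_k(x,Y_1,\dots,Y_k):=\{A\s K_{k+1}\mid\forall^UY\ \tau_{k+1}(x,Y_1,\dots,Y_k,Y)\in A\}.$$
Only $U$ is used here, so all $K_k$ and $\tau_k$ belong to $X_0$. For $x\in X_0$ the value $\tau_0(x)$ thus lies in $X_0\cap H^*$, a set of size $\kappa$. We show that $\tau_0(x)$ determines $\nu^x_n$.

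Fix $A\s K_{n+1}$. We define sets $A_k\s K_k$, independently of $x$. Let $A_n=\{u\in K_n\mid A\in u\}$. Given $A_{k+1}$ with $k<n$, use \eqref{eq: trace} to find $A'_{k+1}\s K_{k+1}$ in $X_{k+1}$ that agrees with $A_{k+1}$ on $X_{k+1}$. Let $A_k=\{u\in K_k\mid A'_{k+1}\in u\}$. If $x$ and $\vec Y=(Y_1,\dots,Y_k)$ belong to $X_{k+1}$, then
\begin{align*}
\forall^{U_{k+1}}Y\ \ \tau_{k+1}(x,\vec Y,Y)\in A_{k+1}
&\iff\forall^{U_{k+1}}Y\ \ \tau_{k+1}(x,\vec Y,Y)\in A'_{k+1}\\
&\iff\forall^{U}Y\ \ \tau_{k+1}(x,\vec Y,Y)\in A'_{k+1}\\
&\iff\tau_k(x,\vec Y)\in A_k.
\end{align*}
The first equivalence holds because $U_{k+1}$ concentrates on $X_{k+1}$. The second holds because the set of $Y$ in question belongs to $X_{k+1}$. Eliminating the quantifiers in the definition of $\nu_n^x$ from the inside out, we obtain that $A\in\nu^x_n$ if and only if $\tau_0(x)\in A_0$.
\end{proof}

The three claims show that $T$ and $\{\nu^x_n\mid x\in B^*\cap X_0,\ n<\omega\}$ are as required.
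\end{proof}

\section{The partition property in $\LP$}\label{sec: partition}

We keep the notation of \S\ref{subsec: reflection}. From Section~\ref{sec: wh} we use only Lemma~\ref{lemma: reflection} and Theorem~\ref{thm: wh}.

\subsection{Extending a coloring beyond $\kappa^+$}
Fix a well-ordering $<^*$ of $V_\chi$ and let $\mathfrak A=(V_\chi,\in,<^*)$. The \emph{hull generated by} a countable set $P\s V_\chi$ is the set of elements definable in $\mathfrak A$ from parameters in $H_\kappa\cup\{\kappa\}\cup P$. The word \emph{hull} always refers to a set of this form. A hull is an elementary submodel of $\mathfrak A$ of size $\kappa$, and it includes each of its elements of size at most $\kappa$.

\begin{lemma}\label{lemma: hulls}
If $N$ is a hull and $A\in N$, then $N\cap A$ is the union of an increasing $\omega$-sequence of sets that belong to $N$ and have size less than $\kappa$.
\end{lemma}
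\begin{proof}
Let $P$ generate $N$. Given a formula $\varphi$, a finite tuple $\vec p$ from $P\cup\{\kappa\}$ and $m<\omega$, consider the set of those members of $A$ that $\varphi$ defines from $\vec p$ and a parameter in $H_{\kappa_m}$. It belongs to $N$ and has size less than $\kappa$. There are countably many such sets, and their union is $N\cap A$. Now take finite unions.
\end{proof}

This lemma is the reason why the exponent has to be countable. For a hull $N$ and a sequence of ordinals $w=\langle w(i)\mid i<\alpha\rangle$, put
$$w^N:=\langle\otp(N\cap w(i))\mid i<\alpha\rangle\in{}^\alpha\kappa^+.$$

\begin{lemma}[Extension]\label{lemma: extension}
Let $\alpha<\omega_1$ and $\rho<\delta^*$, and let $c\colon{}^\alpha\kappa^+\to\kappa$ be in $\LP$. There are $p_0\in V_\chi$ and a function $c^*\colon{}^\alpha\rho\to\kappa$, definable in $\mathfrak A$ from $p_0$, such that
$$c(w^N)=c^*(w)$$
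whenever $N$ is a hull, $p_0\in N$ and $w\in N\cap{}^\alpha\rho$.
\end{lemma}
\begin{proof}
For $w\in{}^\alpha\rho$, a \emph{$w$-chain} is a finite or infinite sequence $\vec b$ of sets in $[\rho]^{<\kappa}$ with $\ran(w)\s b_0\s b_1\s\cdots$. Let $\code_w(\vec b)$ be the sequence of the same length whose $n$-th entry is
$$\langle\otp(b_n),\ \pi_{b_n}\circ w,\ \pi_{b_n}[b_{n-1}]\rangle\in H_\kappa,$$
where $b_{-1}=\emptyset$. If $\vec b$ is infinite, then $x=\code_w(\vec b)$ describes a direct system of ordinals whose limit is isomorphic to $\bigcup_nb_n$, with the points $w(i)$ marked. Hence $x$ determines
$$s_x:=\big\langle\otp\big(w(i)\cap\textstyle\bigcup_nb_n\big)\mid i<\alpha\big\rangle.$$
We define $s_x$ in the same way for every $x\in\R_\kappa$ that describes such a marked system with well-founded limit. The partial map $x\mapsto s_x$ is definable over $H_{\kappa^+}$. So for $\gamma<\kappa$ the set
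$$B_\gamma:=\{x\in\R_\kappa\mid s_x\text{ is defined and }c(s_x)=\gamma\}$$
belongs to $\LP$. By Theorem~\ref{thm: wh}, choose $T^\gamma$ and $\mathcal M^\gamma$ in $V_\chi$ witnessing that $B_\gamma$ is $(\kappa,(2^{|\rho|})^+)$-weakly homogeneous. Let $p_0=\langle\alpha,\rho,\langle T^\gamma,\mathcal M^\gamma\mid\gamma<\kappa\rangle\rangle$.

A \emph{$(\gamma,w)$-position} is a pair $(\vec b,f)$ such that $\vec b$ is a finite $w$-chain and $(\code_w(\vec b),f)\in T^\gamma$. It \emph{covers} a set $a$ if the last entry of $\vec b$ includes $a$. A nonempty family $\mathcal F$ of $(\gamma,w)$-positions is \emph{cofinal} if, for all $r\in\mathcal F$ and $a\in[\rho]^{<\kappa}$, some proper extension of $r$ in $\mathcal F$ covers $a$.

\begin{claim}\label{claim: cofinal decides}
If there is a cofinal family of $(\gamma,w)$-positions, then $c(w^N)=\gamma$ for every hull $N$ with $p_0,w\in N$.
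\end{claim}
\begin{proof}[Proof of claim]
There is such a family $\mathcal F$ in $N$. By Lemma~\ref{lemma: hulls}, write $N\cap\rho=\bigcup_na_n$ with $a_n\in N\cap[\rho]^{<\kappa}$. Choose a strictly increasing sequence of positions $r_n\in\mathcal F\cap N$ such that $r_n$ covers $a_n$. Its union is a pair $(\vec b,f)$ with $\bigcup_nb_n=N\cap\rho$. Thus $x=\code_w(\vec b)$ satisfies $s_x=w^N$, and $f$ witnesses that $x\in p[T^\gamma]\s B_\gamma$.
\end{proof}

\begin{claim}\label{claim: cofinal exists}
For each $w\in{}^\alpha\rho$ there is $\gamma<\kappa$ with a cofinal family of $(\gamma,w)$-positions.
\end{claim}
\begin{proof}[Proof of claim]
Suppose not, and consider any $\gamma<\kappa$. Every nonempty family of $(\gamma,w)$-positions has a member that witnesses the failure of cofinality. Remove such members one at a time, by transfinite recursion, until no position is left. This assigns to each position $r$ an ordinal $o^\gamma(r)$ and a set $a^\gamma(r)\in[\rho]^{<\kappa}$ such that
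\begin{equation}\label{eq: descent}
\text{if $r'$ properly extends $r$ and covers $a^\gamma(r)$, then $o^\gamma(r')<o^\gamma(r)$.}
\end{equation}
Let $\vec b$ be a finite $w$-chain, and let $\nu\in\mathcal M^\gamma$ contain $T^\gamma_{\code_w(\vec b)}$. By the completeness of $\nu$, the map $f\mapsto a^\gamma(\vec b,f)$ takes a single value $a^\gamma(\vec b,\nu)$ on a set in $\nu$.

Let $N$ be a hull containing $p_0$, $w$ and $\langle a^\gamma\mid\gamma<\kappa\rangle$. Since $|\mathcal M^\gamma|\leq\kappa$, we have $\mathcal M^\gamma\s N$ for all $\gamma$. Write $N\cap[\rho]^{<\kappa}=\bigcup_nA_n$ as in Lemma~\ref{lemma: hulls}, and put
$$b_n:=\ran(w)\cup\textstyle\bigcup\{a\in A_n\mid|a|\leq\kappa_n\}.$$
Then $\vec b$ is a $w$-chain of members of $N$, with union $N\cap\rho$. Each $a\in N\cap[\rho]^{<\kappa}$ is included in $b_n$ for all large $n$.

Let $x=\code_w(\vec b)$ and $\gamma=c(w^N)$, so that $x\in B_\gamma$. Take a countably complete sequence $\langle\nu_n\mid n<\omega\rangle$ from $\mathcal M^\gamma$ with $T^\gamma_{x\restriction n}\in\nu_n$. There is $f$ such that each $r_n=(\vec b\restriction n,f\restriction n)$ is a $(\gamma,w)$-position and $a^\gamma(r_n)=a^\gamma(\vec b\restriction n,\nu_n)$. The latter set belongs to $N$, so it is covered by $r_m$ for some $m>n$. By \eqref{eq: descent} we get an infinite descending sequence of ordinals.
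\end{proof}

By Claim~\ref{claim: cofinal decides}, the $\gamma$ in Claim~\ref{claim: cofinal exists} is unique. Let $c^*(w)$ be this $\gamma$.
\end{proof}

\subsection{Good towers}
We now introduce the towers that will stretch a hull. Let $D_n$ be the set of all functions $e$ with $\dom(e)\in\mathcal P_\delta(\kappa_n)$ and $\ran(e)\s\delta$. An ultrafilter $\mu$ on $D_n$ is \emph{fine} if $\forall^\mu e\,(\xi\in\dom(e))$ for each $\xi<\kappa_n$. Let $\mathcal U_n$ be the set of fine $\delta$-complete ultrafilters on $D_n$. For $\mu\in\mathcal U_n$, let $O(\mu)$ be the ultrapower of $\delta^+$ by $\mu$, identified with an ordinal. Since $\kappa$ is a strong limit, $\mathcal U_n\in H_\kappa$ and $O(\mu)<\kappa$.

\begin{definition}
A \emph{tower} is a sequence $t\in\prod_n\mathcal U_n$ such that $t_n$ is the image of $t_{n+1}$ under $e\mapsto e\restriction\kappa_n$. It is \emph{good} if the direct limit of the induced maps $O(t_n)\to O(t_{n+1})$ is well-ordered. In that case $\|t\|$ is the order type of the limit. For each $\xi<\kappa$ the function $e\mapsto e(\xi)$ represents a point of the limit, and $\ell(t)$ is the order type of the set of these points.
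\end{definition}

A tower is a $\kappa$-real, and $\ell(t)\leq\|t\|<\kappa^+$ for good $t$. All these notions are definable over $H_{\kappa^+}$ from $\delta$ and $\langle\kappa_n\mid n<\omega\rangle$.

\begin{lemma}\label{lemma: long towers}
For each $\beta<\kappa^+$ there is a good tower $t$ with $\ell(t)\geq\beta$.
\end{lemma}
\begin{proof}
We may assume that there is a bijection $y\colon\kappa\to\beta$. Let $\mathcal W$ be a fine $\delta$-complete ultrafilter on $\mathcal P_\delta(\kappa)$. For $a\in\mathcal P_\delta(\kappa)$ define $e_a\colon a\to\delta$ by $e_a(\xi)=\otp(y[a]\cap y(\xi))$. Let $t_n$ be the image of $\mathcal W$ under $a\mapsto e_a\restriction\kappa_n$. Then $t$ is a tower. Its limit embeds into the ultrapower of $\delta^+$ by $\mathcal W$, so it is good. If $y(\xi)<y(\xi')$, then $e_a(\xi)<e_a(\xi')$ for almost all $a$. Hence $\ell(t)\geq\beta$.
\end{proof}

Let $j\colon V_{\chi_0}\to V_{\chi'}$ be as in Lemma~\ref{lemma: reflection}(2), with $W=j(\delta)>\kappa$. Note that $W$ is inaccessible. For $\mu\in\mathcal U_n$, the ultrafilter $j(\mu)$ is fine and $W$-complete, so $j[\kappa_n]\s\dom(e)$ for $j(\mu)$-almost all $e$. Let $\mu^j$ be the image of $j(\mu)$ under
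$$e\mapsto e\circ(j\restriction\kappa_n).$$
This is a $W$-complete ultrafilter on ${}^{\kappa_n}W$.

\begin{lemma}[Lifting]\label{lemma: lifting}
Let $t$ be a good tower, and let $A_n\in(t_n)^j$ for $n<\omega$. Then there is $e\colon\kappa\to W$ with $e\restriction\kappa_n\in A_n$ for all $n$.
\end{lemma}
\begin{proof}
Suppose not. Consider the set of all $v\in{}^{\kappa_n}W$, for $n<\omega$, such that $v\restriction\kappa_m\in A_m$ for all $m\leq n$. Ordered by extension, it is a well-founded tree of size at most $W$. So its rank function $r$ takes values in $W^+$. Put $g_n(e)=r(e\circ(j\restriction\kappa_n))$, which is defined for $j(t_n)$-almost all $e$. For $j(t_{n+1})$-almost all $e$ we have $g_{n+1}(e)<g_n(e\restriction j(\kappa_n))$. Since $j(\delta^+)=W^+$, the sequence $\langle g_n\mid n<\omega\rangle$ witnesses in $V_{\chi'}$ that $j(t)$ is not good. This contradicts elementarity.
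\end{proof}

\subsection{Stretching a hull}\label{subsec: stretching}
Fix $0<\alpha<\omega_1$ and $c\colon{}^\alpha\kappa^+\to\kappa$ in $\LP$. By Lemma~\ref{lemma: reflection}(2), choose embeddings $k_i$, $i<\alpha$, of the above kind such that the cardinals $W_i=k_i(\delta)$ are strictly increasing and above $\kappa$. Fix $\rho<\delta^*$ above all the $W_i$. Let $p_0$ and $c^*$ be given by Lemma~\ref{lemma: extension}, and put
$$w=\langle W_i\mid i<\alpha\rangle,\qquad p=\langle p_0,w,\langle k_i\mid i<\alpha\rangle\rangle.$$
For $\zeta<\omega\cdot\alpha$, let $i(\zeta)$ be the $i$ with $\omega\cdot i\leq\zeta<\omega\cdot(i+1)$.

\begin{definition}
A \emph{schedule} is a sequence $\vec t=\langle t^\zeta\mid\zeta<\eta\rangle$ of good towers, where $\eta\leq\omega\cdot\alpha$. We write $\nu^\zeta_n=(t^\zeta_n)^{k_{i(\zeta)}}$. A \emph{realization} of $\vec t$ consists of functions $e_\zeta\colon\kappa\to W_{i(\zeta)}$ for $\zeta<\eta$, and hulls $N_\zeta$ for $\zeta\leq\eta$, such that:
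\begin{enumerate}
\item $N_\zeta$ is generated by $\{p\}\cup\{e_\xi\restriction\kappa_n\mid\xi<\zeta,\ n<\omega\}$;
\item $e_\zeta\restriction\kappa_n\in\bigcap(\nu_n^\zeta\cap N_\zeta)$ for all $n<\omega$.
\end{enumerate}
\end{definition}

Since $|N_\zeta|=\kappa$, the intersection in (2) belongs to $\nu^\zeta_n$. So every schedule has a realization, by Lemma~\ref{lemma: lifting}. Note also that $\nu_n^\zeta\in N_0$, because it is definable from $p$ and members of $H_\kappa$.

\begin{lemma}\label{lemma: realization}
Every realization of a schedule has the following properties.
\begin{enumerate}
\item If $\gamma\in N_\zeta\cap W_{i(\zeta)}$, then $N_{\zeta+1}\cap\gamma=N_\zeta\cap\gamma$.
\item $\otp(N_{\zeta+1}\cap W_{i(\zeta)})\geq\ell(t^\zeta)$.
\item For each formula $\varphi$, $a\in H_\kappa$, $n<\omega$ and $\zeta_1<\dots<\zeta_m<\eta$, we have $\mathfrak A\models\varphi(a,p,e_{\zeta_1}\restriction\kappa_n,\dots,e_{\zeta_m}\restriction\kappa_n)$ if and only if
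$$\forall^{\nu_n^{\zeta_1}}v_1\cdots\forall^{\nu_n^{\zeta_m}}v_m\ \ \mathfrak A\models\varphi(a,p,v_1,\dots,v_m).$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A member of $N_{\zeta+1}\cap\gamma$ has the form $g(e_\zeta\restriction\kappa_n)$, where $g\in N_\zeta$ maps ${}^{\kappa_n}W_{i(\zeta)}$ into $\gamma$. By completeness $g$ takes some value $\xi$ on a set in $\nu_n^\zeta$. Both $\xi$ and $g^{-1}\{\xi\}$ belong to $N_\zeta$, so $g(e_\zeta\restriction\kappa_n)=\xi\in N_\zeta$.

(2) Suppose that $\xi,\xi'<\kappa_n$ and $e(\xi)<e(\xi')$ for $t^\zeta_n$-almost all $e$. Then $\{v\mid v(\xi)<v(\xi')\}\in\nu^\zeta_n\cap N_\zeta$, and so $e_\zeta(\xi)<e_\zeta(\xi')$. Thus $\ran(e_\zeta)$, which is a subset of $N_{\zeta+1}\cap W_{i(\zeta)}$, has order type at least $\ell(t^\zeta)$.

(3) We use induction on $m$, the case $m=0$ being trivial. The set
$$A=\{v\in{}^{\kappa_n}W_{i(\zeta_m)}\mid\mathfrak A\models\varphi(a,p,e_{\zeta_1}\restriction\kappa_n,\dots,e_{\zeta_{m-1}}\restriction\kappa_n,v)\}$$
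belongs to $N_{\zeta_m}$. So $e_{\zeta_m}\restriction\kappa_n\in A$ if and only if $A\in\nu_n^{\zeta_m}$. The latter is a statement about $p$, the first $m-1$ functions, and $\langle a,i(\zeta_m),t_n^{\zeta_m}\rangle\in H_\kappa$. The induction hypothesis applies to it.
\end{proof}

Clause (3) lets us describe realizations inside $\LP$. Let $z$ be the set of all tuples $\langle\varphi,a,n,\langle(i_l,\mu_l)\mid1\leq l\leq m\rangle\rangle$, with $a\in H_\kappa$, $i_l<\alpha$ and $\mu_l\in\mathcal U_n$, such that
$$\forall^{\nu_1}v_1\cdots\forall^{\nu_m}v_m\ \ \mathfrak A\models\varphi(a,p,v_1,\dots,v_m),\qquad\text{where }\nu_l=(\mu_l)^{k_{i_l}}.$$
Then $z\s H_\kappa$, and so $z\in H_{\kappa^+}$.

A \emph{term} for a schedule of length $\eta$ is a tuple $\tau=\langle\varphi,a,n,\zeta_1,\dots,\zeta_m\rangle$ with $a\in H_\kappa$ and $\zeta_1<\dots<\zeta_m<\eta$. Its \emph{value} in a realization is the least $\xi<\rho$ such that $\mathfrak A\models\varphi(\xi,a,p,e_{\zeta_1}\restriction\kappa_n,\dots,e_{\zeta_m}\restriction\kappa_n)$, or $0$ if there is none. The values of the terms are exactly the members of $N_\eta\cap\rho$. By Lemma~\ref{lemma: realization}(3), whether one term has a smaller value than another can be read off from $z$ and finitely many of the ultrafilters $t^\zeta_n$. Consequently
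$$h(\vec t\,):=\otp(N_\eta\cap\rho)<\kappa^+$$
does not depend on the realization, and the function $h$ is definable over $H_{\kappa^+}$ with parameters.

\begin{lemma}[Boundedness]\label{lemma: boundedness}
Let $\beta<\kappa^+$. Then $h$ is bounded below $\kappa^+$ on the set of schedules all of whose towers satisfy $\|t^\zeta\|\leq\beta$.
\end{lemma}
\begin{proof}
There are countably many possible lengths, so fix $\eta\leq\omega\cdot\alpha$. A \emph{certified schedule} is a sequence of towers $\langle t^\zeta\mid\zeta<\eta\rangle$ together with order-preserving maps $g^\zeta_n\colon O(t_n^\zeta)\to\beta$ that commute with the maps $O(t^\zeta_n)\to O(t^\zeta_{n+1})$. Such maps exist if and only if each $t^\zeta$ is good and $\|t^\zeta\|\leq\beta$.

Write $\eta=\bigcup_mu_m$ and $\beta=\bigcup_mI_m$ as increasing unions, with $u_m$ finite and $|I_m|<\kappa$. The \emph{$m$-th approximation} of a certified schedule records $m$ and, for all $\zeta\in u_m$ and $n\leq m$:
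\begin{itemize}
\item the ultrafilter $t_n^\zeta$;
\item the function $r^\zeta_n\colon O(t_n^\zeta)\to\omega$ sending $\xi$ to the least $l$ with $g^\zeta_n(\xi)\in I_l$;
\item the restriction of $g_n^\zeta$ to $\{\xi\mid r_n^\zeta(\xi)\leq m\}$.
\end{itemize}
As $\kappa$ is a strong limit, there are at most $\kappa$ approximations altogether.

Consider an infinite sequence of approximations, each properly extending the previous one. They may come from different certified schedules, but their union is again a certified schedule. Indeed, the functions $r_n^\zeta$ guarantee that the maps $g^\zeta_n$ are total. Each instance of the remaining requirements is visible in a single approximation.

Define a relation on pairs consisting of an approximation and a term. Put $(b',\tau')\lhd(b,\tau)$ if $b'$ properly extends $b$, and the ultrafilters recorded in $b'$ suffice to read off from $z$ that $\tau'$ has a smaller value than $\tau$. An infinite $\lhd$-descending sequence would give a certified schedule, and in a realization of that schedule the values of the terms would descend. So $\lhd$ is well-founded. Its field has size at most $\kappa$, so its height is some $\beta'<\kappa^+$.

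Now take a certified schedule $\vec t$ and a realization of it. By induction on $\xi\in N_\eta\cap\rho$, if $\tau$ has value $\xi$ and $b$ is any approximation of this certified schedule, then $(b,\tau)$ has $\lhd$-rank at least $\otp(N_\eta\cap\xi)$. Hence $h(\vec t\,)\leq\beta'$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{thm: partition}
Let $\alpha<\omega_1$, and let $c\colon[\kappa^+]^\alpha\to\kappa$ be in $\LP$. There is a club $C\s\kappa^+$ in $\LP$ such that $c$ is constant on $[C]^\alpha_*$.
\end{theorem}
\begin{proof}
We may assume that $\alpha>0$. Extend $c$ to ${}^\alpha\kappa^+$ by the value $0$, and adopt the notation of \S\ref{subsec: stretching}. For $\beta<\kappa^+$ put
\begin{align*}
G_0(\beta)&:=\min\{\|t\|\mid t\text{ is a good tower and }\ell(t)\geq\beta\},\\
G_1(\beta)&:=\sup\{h(\vec t\,)\mid\vec t\text{ is a schedule and }\|t^\zeta\|\leq\beta\text{ for all }\zeta\}.
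\end{align*}
By Lemmas~\ref{lemma: long towers} and~\ref{lemma: boundedness} these functions map $\kappa^+$ into $\kappa^+$. They are definable over $H_{\kappa^+}$ with parameters. So the club $C$ of nonzero limit ordinals closed under $G_0$ and $G_1$ belongs to $\LP$.

Let $s\in[C]^\alpha_*$. We show that $c(s)=c^*(w)$. For each $i<\alpha$ fix a sequence $\langle\beta_{i,m}\mid m<\omega\rangle$ cofinal in $s(i)$. Choose good towers $t^{\omega\cdot i+m}$ with
$$\ell(t^{\omega\cdot i+m})\geq\beta_{i,m}\quad\text{and}\quad\|t^{\omega\cdot i+m}\|=G_0(\beta_{i,m})<s(i).$$
This is a schedule $\vec t$ of length $\omega\cdot\alpha$. Take a realization of it, and let $N=N_{\omega\cdot\alpha}$.

Fix $i<\alpha$, and let $\zeta=\omega\cdot i+m$. The towers with index below $\omega\cdot i$ have norm at most $\sup_{i'<i}s(i')$, which is less than $s(i)$. There are only $m$ further towers before $\zeta$. So the norms in $\vec t\restriction\zeta$ are bounded by some $\beta<s(i)$, and
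$$\otp(N_\zeta\cap W_i)\leq h(\vec t\restriction\zeta)\leq G_1(\beta)<s(i).$$
On the other hand, $\otp(N_{\zeta+1}\cap W_i)\geq\beta_{i,m}$ by Lemma~\ref{lemma: realization}(2). By Lemma~\ref{lemma: realization}(1), the sets $N_{\omega\cdot i+m}\cap W_i$, for $m<\omega$, form a chain of end-extensions. Their union $N_{\omega\cdot(i+1)}\cap W_i$ therefore has order type exactly $s(i)$. At each later stage $\zeta$ we have $W_i\in N_\zeta\cap W_{i(\zeta)}$, so by Lemma~\ref{lemma: realization}(1) nothing is added below $W_i$. Hence $\otp(N\cap W_i)=s(i)$.

We have shown that $w^N=s$. By Lemma~\ref{lemma: extension}, $c(s)=c^*(w)$.
\end{proof}

\begin{theorem}\label{thm: coding}
Every $S\s\kappa^+$ in $\LP$ is $\Delta_1$-definable over $H_{\kappa^+}$ with parameters.
\end{theorem}
\begin{proof}
Apply \S\ref{subsec: stretching} with $\alpha=1$ and with the characteristic function of $S$ as $c$. The set $S^*=\{\xi<\rho\mid c^*(\langle\xi\rangle)=1\}$ is definable in $\mathfrak A$ from $p$. Let $t$ be a good tower, and consider a realization of the schedule $\langle t\rangle$. By Lemma~\ref{lemma: extension}, each $\xi\in N_1\cap\rho$ satisfies
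$$\otp(N_1\cap\xi)\in S\iff\xi\in S^*.$$
By Lemma~\ref{lemma: realization}(3), whether the value of a term lies in $S^*$ can be read off from $z$ and $t$. By Lemmas~\ref{lemma: long towers} and~\ref{lemma: realization}(2), the ordinals $h(\langle t\rangle)$ are unbounded in $\kappa^+$.

It follows that $\beta\in S$ if and only if there are a good tower $t$ and a term $\tau$ such that, according to $z$ and $t$, the term $\tau$ has rank $\beta$ in the prewellordering of terms and its value lies in $S^*$. Goodness is witnessed by a commuting sequence of order-preserving maps into an ordinal, and the rank is witnessed by a rank function. These witnesses lie in $H_{\kappa^+}$. Everything else is $\Delta_0$ in the parameters $H_\kappa$, $z$, $\delta$ and $\langle\kappa_n\mid n<\omega\rangle$. So $S$ is $\Sigma_1$-definable, and the same argument applies to $\kappa^+\setminus S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
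Let $\kappa^*$ be the given cardinal and let $\kappa$ be its reflection from \S\ref{subsec: reflection}. By Theorem~\ref{thm: partition}, Lemma~\ref{lemma: club form} and Theorem~\ref{thm: coding}, clauses (1)--(3) hold for $\kappa$ in $\LP$. By Lemma~\ref{lemma: reflection}(3), they hold for $\kappa^*$ in $L(\mathcal P(\kappa^*))$.
\end{proof}

\section{The axiom $I_0$ and the first singular cardinal}\label{sec: applications}

We now release the notation of Sections~\ref{sec: wh} and~\ref{sec: partition}.

\subsection{Partition relations under $I_0$}
We use the following form of inverse limit reflection. Here $\Theta$ is the supremum of the ordinals onto which $V_{\kappa+1}$ can be mapped in $L(V_{\kappa+1})$.

\begin{fact}[Cramer {\cite[\S3]{Cra15}}]\label{fact: Cramer}
Assume $I_0(\kappa)$. For unboundedly many $\xi<\Theta$ there are $\bar\kappa<\kappa$, an ordinal $\bar\xi$ and an elementary embedding
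$$J\colon L_{\bar\xi}(V_{\bar\kappa+1})\to L_\xi(V_{\kappa+1})$$
with $J(\bar\kappa)=\kappa$. The embedding $J$ extends an inverse limit $j_0\circ j_1\circ\cdots$ of elementary embeddings $j_n\colon V_{\kappa+1}\to V_{\kappa+1}$, whose critical points are strictly increasing with supremum $\bar\kappa$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm: I0}]
By Lemma~\ref{lemma: club form} it suffices to prove the following two statements in $L(V_{\kappa+1})$:
\begin{enumerate}
\item[(a)] every subset of $\kappa^+$ is $\Delta_1$-definable over $H_{\kappa^+}$;
\item[(b)] for $\alpha<\omega_1$, every $c\colon[\kappa^+]^\alpha\to\kappa$ is constant on $[C]^\alpha_*$ for some club $C$ that is $\Delta_1$-definable over $H_{\kappa^+}$.
\end{enumerate}
The structure $H_{\kappa^+}$ is uniformly interpretable in $V_{\kappa+1}$. So there is a first-order sentence $\Phi$ such that $(V_{\kappa+1},\in,A)\models\Phi$ exactly when $A$ codes a counterexample to (a) or (b). The same sentence works at every $\bar\kappa=|V_{\bar\kappa}|$ of cofinality $\omega$.

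Suppose that some $A\in L(V_{\kappa+1})$ codes a counterexample. Then $A\in L_\xi(V_{\kappa+1})$ for some $\xi<\Theta$ as in Fact~\ref{fact: Cramer}. By elementarity there is $\bar A\in L(V_{\bar\kappa+1})$ with $(V_{\bar\kappa+1},\in,\bar A)\models\Phi$. The set $\bar A$ is constructed before stage $(2^{\bar\kappa})^+<\kappa$, so it lies in $L(\mathcal P(\bar\kappa))$ as computed in $V_\kappa$.

Now $V_\kappa$ is a model of $\zfc$ in which $\crit(j_0)$ is supercompact; see \cite[\S4]{Dim18}. Moreover, $\bar\kappa$ is a strong limit cardinal of cofinality $\omega$ above $\crit(j_0)$. Clauses (1) and (3) of Theorem~\ref{thm: main}, applied in $V_\kappa$, give (a) and (b) for $\bar\kappa$. This contradicts the choice of $\bar A$.
\end{proof}

\subsection{Partition relations at $\aleph_{\omega+1}$}

\begin{proof}[Proof of Theorem~\ref{thm: aleph omega}]
After the usual preparation, assume that $\gch$ holds and $\delta$ is supercompact. Let $\kappa=\delta^{+\omega}$ and $N=\LP^V$. Let $G$ be generic for $\mathbb P=\mathrm{Col}(\omega_1,\delta)$. In $V[G]$, $\gch$ holds, $\kappa=\aleph_\omega$, $\kappa^+$ is preserved, and there are no new countable sequences of ground model sets. In particular, the sets $[\kappa^+]^\alpha$ and $[C]^\alpha_*$ do not change for $\alpha<\omega_1$ and $C\in V$.

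A set $A\s\kappa$ of $V[G]$ lies in $V$ if and only if $A\cap\delta^{+n}\in H_\kappa^V$ for all $n$. Hence $H_{\kappa^+}^V$ is $\Sigma_1$-definable with parameters over $H_{\kappa^+}^{V[G]}$. Conversely, each subset of $\kappa$ in $V[G]$ has a name in $H^V_{\kappa^+}$. Therefore $\LP^{V[G]}=N[G]$.

Let $c\colon[\kappa^+]^\alpha\to\kappa$ be in $N[G]$, with name $\dot c\in N$. Work in $N$. For $r\in\mathbb P$, let $c_r(s)=\gamma+1$ if $r\Vdash\dot c(\check s)=\check\gamma$ for some $\gamma<\kappa$, and $c_r(s)=0$ otherwise. By Theorem~\ref{thm: main} and $\dc_\kappa$ there is a single club $C\in N$ such that every $c_r$ is constant on $[C]^\alpha_*$. Some $r\in G$ decides $\dot c$ at one member of $[C]^\alpha_*$, and then it forces the same value at all of them. By Lemma~\ref{lemma: club form}, clauses (1) and (2) hold in $N[G]$.

Finally, let $S\s\kappa^+$ have a name $\dot S\in N$. Each set $S_r=\{\beta\mid r\Vdash\check\beta\in\dot S\}$ is $\Sigma_1$-definable over $H^V_{\kappa^+}$, and a sequence of such definitions belongs to $H^V_{\kappa^+}$. So $S=\bigcup_{r\in G}S_r$ is $\Sigma_1$-definable over $H_{\kappa^+}^{V[G]}$. The same holds for its complement, which gives clause (3).
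\end{proof}

\section{Open Questions}\label{sec: questions}

Our stretching argument only reaches ordinals of countable cofinality. Under $I_0$, the club filter on an uncountable cofinality need not be an ultrafilter in $L(V_{\kappa+1})$; see \cite[\S9]{Dim18}. It does split into fewer than $\kappa$ ultrafilters there, by Woodin's analysis \cite{Woo11}.

\begin{question}
Let $\kappa$ be as in Theorem~\ref{thm: main}, and let $\mu<\kappa$ be regular and uncountable. In $\LP$, is the club filter on $E^{\kappa^+}_\mu$ an intersection of fewer than $\kappa$ ultrafilters?
\end{question}

Under $\ad$, the ultrapower of $\omega_1$ by the club filter is $\omega_2$, and this is the first step toward the partition properties of $\omega_2$. In the context of $I_0$, Goldberg \cite{Gol} asks whether the corresponding ultrapower of $\kappa^+$ is at least smaller than $\kappa^{+\kappa}$. Theorem~\ref{thm: coding} describes all the functions involved, but it does not seem to compute the ultrapower.

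\begin{question}
In $\LP$, is the ultrapower of $\kappa^+$ by the measure of Theorem~\ref{thm: main}\textup{(2)} equal to $\kappa^{++}$? Does some cardinal $\gamma>\kappa^+$ satisfy $\gamma\to(\gamma)^\omega_2$ there?
\end{question}

Supercompactness entered the proof through Magidor models, while $U$ only had to be fine and complete.

\begin{question}
Does Theorem~\ref{thm: main} hold above a strongly compact cardinal? Do its conclusions hold in the Merimovich extension studied in \cite{DPT,PT}, if the inaccessible cardinal there is taken sufficiently large?
\end{question}

\end{document}
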